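\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}\newcommand{\cJ}{\mathcal J}
\newcommand{\CI}{\mathcal{CI}}\newcommand{\sP}{\mathsf P}
\newcommand{\fp}{\mathfrak p}\newcommand{\ft}{\mathfrak t}
\newcommand{\ot}{\otimes}\newcommand{\bD}{\mathbf D}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\cone}{cone}

\begin{document}
\title{Power operations and the unbounded Kasparov product}
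\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19K35; Secondary 19L20, 46L80, 58J30}
\keywords{$KK$-theory, Kasparov product, $\lambda$-ring, Baum--Connes conjecture, spectral flow}

\begin{abstract}
The unbounded Kasparov product of a cycle with itself is invariant under permutations. We use this to obtain tensor power functors $KK^G\to KK^{G\wr S_n}$ for locally compact groups $G$. These functors preserve the category generated by the proper algebras, and they make Kasparov's ring $KK^G(\C,\C)$ a special $\lambda$-ring.

We deduce that the strong Baum--Connes property $\gamma=1$ is closed under extensions of countable groups, and that this property and $K$-amenability are commensurability invariants. We also show that one almost equivariant Dirac--Schr\"odinger operator of non-zero index makes the assembly map integrally injective for all coefficients.
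\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Kasparov's approach to the Novikov conjecture \cite{Kas}, a Dirac operator on a proper $G$-space is coupled to an almost equivariant potential. The outcome is a Dirac--Schr\"odinger operator whose class $\gamma$ in the ring $R(G):=KK^G(\C,\C)$ controls the Baum--Connes assembly map. Kaad and Lesch \cite{KL} derived the index theory of such operators from the explicit formula $D_1\ot1+1\ot_\nabla D_2$ for the Kasparov product, continuing work of Baaj--Julg \cite{BJ}, Kucerovsky \cite{Kuc} and Mesland \cite{Mes}.

An explicit formula has symmetries that a homotopy class lacks. The $n$-fold exterior product of an unbounded cycle $(E,D)$ with itself is given by
\[
\bD_n=D^{(1)}+\dots+D^{(n)}\quad\text{on }E^{\ot n},
\]
and this operator commutes with the symmetric group. Atiyah \cite{At} obtained the operations of topological $K$-theory from the same symmetry. We carry his construction over to equivariant $KK$-theory and use it to remove two restrictions from Kasparov's method.

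The first restriction concerns finite groups. The extension theorems of Oyono-Oyono \cite{OO} and Chabert--Echterhoff \cite{CE} require a hypothesis on the preimage of every finite subgroup of the quotient, and not just on the kernel. Schick \cite{Sch} handles certain finite extensions by cohomological arguments. Meyer \cite{Mey25} shows that the hypothesis cannot be omitted for the conjecture with a given coefficient algebra. The second restriction is that $\gamma$ must restrict to $1$ on every compact subgroup. An operator of some other non-zero index classically gives only rational information; compare \cite{CGM}.

Write $G_n=G\wr S_n=G^n\rtimes S_n$. Let $\CI_G\subset KK^G$ be the localizing subcategory generated by the algebras induced from compact subgroups. Our basic result is the following.

\begin{theorem}\label{t:A}
Let $G$ be a second countable locally compact group and let $n\ge1$.
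\begin{enumerate}
\item There is a functor $\Pi_n:KK^G\to KK^{G_n}$ with $\Pi_n(A)=A^{\ot n}$ and $\Pi_n[E,D]=[E^{\ot n},\bD_n]$ for every unbounded cycle $(E,D)$.
\item $\Pi_n$ maps $\CI_G$ into $\CI_{G_n}$.
\item The restrictions of the operators $\bD_k$ to the graded exterior powers make $R(G)$ a special $\lambda$-ring, naturally in $G$.
\end{enumerate}
\end{theorem}

For algebras without group action, tensor power functors were constructed from asymptotic morphisms by Izumi \cite{Iz} for the flip, and by Chakraborty, Echterhoff, Kranz and Nishikawa \cite{CEKN} in general. Bunke \cite{Bu} develops multiplicative induction for finite groups and groupoids. Filtering a power by induced pieces, as we do for (2), is familiar from norms in equivariant homotopy theory \cite{HHR}. We have not found the unbounded formula, or parts (2) and (3), in the literature.

We say that $G$ has the \emph{strong Baum--Connes property} if $\C\in\CI_G$. This means that a $\gamma$-element exists and equals $1$, and it implies the Baum--Connes conjecture with coefficients.

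\begin{theorem}\label{t:B}
\begin{enumerate}
\item Let $H\subset G$ be an open subgroup of finite index. If $H$ has the strong Baum--Connes property, so does $G$. If $H$ is $K$-amenable, so is $G$.
\item Let $\varphi:G\to Q$ be a continuous homomorphism, where $Q$ is totally disconnected and has the strong Baum--Connes property. If the preimage of one compact open subgroup has the property, so does $G$. In particular, the property is closed under extensions of countable groups.
\item Let $N$ be a $K$-amenable normal subgroup of a countable group $G$. If $G/N$ has the strong Baum--Connes property, for instance if it is amenable, then $G$ is $K$-amenable.
\end{enumerate}
\end{theorem}

The second restriction is removed by a determinant argument: the $m$-th exterior power of a class of index $m$ has index $1$.

\begin{theorem}\label{t:C}
Let $G$ be countable, and suppose that some $x\in R(G)$ of non-zero index factors through a proper $G$-algebra. Then the assembly map
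\[
\mu_A:K^{\mathrm{top}}_*(G,A)\to K_*(A\rtimes_rG)
\]
is injective for every separable $G$-$C^*$-algebra $A$. If the finite subgroups of $G$ have bounded order, then $G$ has a $\gamma$-element.
\end{theorem}

By \cite{KL}, the hypothesis holds as soon as one almost equivariant family on a proper $G$-manifold has non-zero spectral flow; see Theorem \ref{t:DS}. The manifold need not be contractible or cocompact, and nothing is assumed about the characters of $x$ on finite subgroups.

These results are structural. They do not settle the Baum--Connes or Novikov conjecture for a specific group for which it is open. We also cannot treat extensions with an infinite compact quotient.

We shall use the following results of Meyer and Nest. A \emph{weak equivalence} is a morphism in $KK^G$ that is invertible over every compact subgroup.

\begin{theorem}[\cite{MN}]\label{t:MN}
The category $KK^G$ is triangulated and has countable direct sums. Its exact triangles are those isomorphic to mapping cone triangles of equivariant $*$-homomorphisms. An extension with an equivariant completely positive contractive section gives an exact triangle. Moreover:
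\begin{enumerate}
\item $\CI_G$ contains all proper $G$-algebras.
\item If $A\in\CI_G$, then $KK^G(A,\cdot)$ turns weak equivalences into isomorphisms.
\item There is a weak equivalence $\delta\in KK^G(\sP,\C)$ with $\sP\in\CI_G$. The assembly map $\mu_A$ is identified with the map induced by $\delta\ot\id_A$ on $K_*(\,\cdot\rtimes_rG)$.
\end{enumerate}
\end{theorem}

A \emph{dual Dirac morphism} is a class $\eta\in KK^G(\C,\sP)$ with $\delta\ot_\C\eta=\id_\sP$. The $\gamma$-element is then $\eta\ot_\sP\delta$.

Section \ref{s:sym} introduces symmetric products of a Kasparov module and proves existence and uniqueness. Section \ref{s:fun} establishes functoriality and the unbounded formula. Section \ref{s:prop} treats powers of proper algebras, and Section \ref{s:lam} constructs the $\lambda$-ring. Theorems \ref{t:B} and \ref{t:C} are proved in Sections \ref{s:ext} and \ref{s:DS}.

\section{Symmetric products of Kasparov modules}\label{s:sym}

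We first need a description of the $n$-th power that depends only on the bounded cycle. It is a symmetric version of the positivity condition of Connes and Skandalis \cite{CS}.

\begin{conv}
Groups are second countable and locally compact. Objects of $KK^G$ are separable, trivially graded $G$-$C^*$-algebras, and their tensor products are minimal. Hilbert modules are countably generated and $\Z/2$-graded. Their tensor products, and all commutators, are graded.

For a $G$-equivariant $A$-$B$ Hilbert bimodule $E$ put
\begin{align*}
\cD(E)&=\{T\in\cL(E):[T,a]\in\cK(E)\text{ for all }a\in A\},\\
\cJ(E)&=\{T\in\cL(E):Ta,\ aT\in\cK(E)\text{ for all }a\in A\}.
\end{align*}
Then $\cJ(E)$ is a $G$-invariant ideal in the $C^*$-algebra $\cD(E)$. A \emph{cycle} $(E,F)$ is given by an odd selfadjoint contraction $F\in\cD(E)$ such that $g\mapsto g(F)$ is norm continuous and $F^2-1,\ g(F)-F\in\cJ(E)$.

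The group $G_n$ acts on the $A^{\ot n}$-$B^{\ot n}$ bimodule $E^{\ot n}$, with the Koszul sign rule. We write $T^{(i)}$ for $T$ acting on the $i$-th factor. Thus $[S^{(i)},T^{(j)}]=0$ for $i\ne j$, and $\sigma(T^{(i)})=T^{(\sigma i)}$ for $\sigma\in S_n$.
\end{conv}

\subsection{Uniqueness}
Fix a cycle $(E,F)$ and put $\Phi=\sum_iF^{(i)}$. The summands anticommute, so $\Phi^2\le n$.

\begin{dfn}\label{d:sym}
A \emph{symmetric product} of $(E,F)$ is an odd, selfadjoint, $G_n$-continuous operator $T\in\cD(E^{\ot n})$ such that
\begin{enumerate}
\item $g(T)-T\in\cJ(E^{\ot n})$ for all $g\in G_n$;
\item for some $c>0$ and all $a\in A^{\ot n}$ we have $a([T,\Phi]-c)a^*\ge0$ modulo compact operators.
\end{enumerate}
\end{dfn}

\begin{lemma}\label{l:unique}
A symmetric product $T$ is invertible modulo $\cJ(E^{\ot n})$. Let $\chi:\mathbb R\to[-1,1]$ be continuous, odd, and equal to the sign function outside a sufficiently small neighbourhood of $0$. Then $(E^{\ot n},\chi(T))$ is a $G_n$-cycle. Its class depends neither on $\chi$ nor on $T$.
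\end{lemma}

\begin{proof}
For $\varepsilon>0$ we have $[T,\Phi]\le\varepsilon^{-1}T^2+\varepsilon n$. Take $\varepsilon=c/2n$ and put $r=c/(2\sqrt n)$. Condition (2) then gives $a(T^2-r^2)a^*\ge0$ modulo compacts.

Let $f\in C_c(-r,r)$ be real. Since $f(T)$ commutes with $a$ modulo compacts,
\[
af(T)(T^2-r^2)f(T)a^*\ge0\quad\text{modulo compacts}.
\]
This operator is also at most $-\varepsilon'af(T)^2a^*$ for some $\varepsilon'>0$. Hence $af(T)$ is compact. So the spectrum of $T$ in $\cD/\cJ$ misses $(-r,r)$.

By (1), the image of $T$ in $\cD/\cJ$ is invariant. Therefore $\chi(T)$ defines a cycle, and changing $\chi$ changes it by an element of $\cJ$. Finally, if $T_0$ and $T_1$ are symmetric products, so is $T_t=(1-t)T_0+tT_1$, with a constant $c$ independent of $t$. Thus $\chi(T_t)$ is an operator homotopy.
\end{proof}

\subsection{Existence}
We use weights of the kind introduced in \cite{BJ}. Let $\mathcal C$ be the unital $C^*$-algebra generated by $\cK(E)$, $A$ and the translates $g(F)$. It is separable and graded, and $G$ acts continuously on it. The ideal $J=\mathcal C\cap\cJ(E)$ contains $\cK(E)$, $F^2-1$ and all $g(F)-F$. Choose an even strictly positive contraction $s\in J$ and a dense sequence $(a_l)$ in $A$.

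\begin{lemma}\label{l:weight}
There are continuous functions $f_k:[0,1]\to[0,1]$, vanishing near $0$ and equal to $1$ on $[1/k,1]$, with the following property. For
\[
W_N=w_N(s),\qquad w_N=1+\sum_{k\le N}(1-f_k),
\]
the sequences
\[
[W_N,x],\qquad W_Nt,\qquad g(W_N)-W_N
\]
converge in norm, locally uniformly in $g\in G$. Here $x$ is $F$ or some $a_l$, and $t$ is $[F,a_l]$, $F^2-1$ or $g(F)-F$.
\end{lemma}

\begin{proof}
Functions of $s$ of the stated kind form an approximate unit of $J$. By the convexity argument of \cite[Lemma 1.4]{Kas}, convex combinations of them can be made quasicentral for $\mathcal C$, and asymptotically invariant uniformly on compact subsets of $G$.

Exhaust $G$ by compact sets $C_k$ with $C_k$ in the interior of $C_{k+1}$. Choose $u_k=f_k(s)$ so that $[u_k,x]$, $(1-u_k)t$ and $g(u_k)-u_k$ have norm at most $2^{-k}$ for $l\le k$ and $g\in C_k$. The three sequences are then partial sums of absolutely convergent series.
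\end{proof}

\begin{prop}\label{p:exist}
Every cycle has a symmetric product.
\end{prop}

\begin{proof}
Let $\mathbf J\subset\cJ(E^{\ot n})$ be the closed span of the products $t_1^{(1)}\cdots t_n^{(n)}$ with $t_i\in J$. Its multiplier algebra lies in $\cL(E^{\ot n})$ and contains every $\mathcal C^{(i)}$. It also contains the bounded continuous functions of $(s^{(1)},\dots,s^{(n)})$ on $(0,1]^n$. We write $\equiv$ for congruence modulo $\mathbf J$.

The function $w=\lim w_N$ is continuous on $(0,1]$ and tends to $\infty$ at $0$. Let $R$ and $M_i$ be the operators given by the functions
\[
\frac1{\sum_jw(\tau_j)}\qquad\text{and}\qquad\frac{w(\tau_i)}{\sum_jw(\tau_j)},\qquad \tau\in(0,1]^n.
\]
Then $R\in\mathbf J$ and $\sum_iM_i=1$. Define $R_N$ and $M_{i,N}=R_NW_N^{(i)}$ in the same way from $w_N$. By Dini's theorem $R_N\to R$ in norm, and $M_{i,N}\to M_i$ strictly.

For $x,t$ as in Lemma \ref{l:weight} and $g=(g_j)\in G^n$ we have
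\begin{align*}
[M_{i,N},x^{(j)}]&=R_N[W_N,x]^{(j)}(\delta_{ij}-M_{i,N}),\\
M_{i,N}t^{(i)}&=R_N(W_Nt)^{(i)},\\
g(M_{i,N})-M_{i,N}&=g(R_N)\sum_j\bigl(g_j(W_N)-W_N\bigr)^{(j)}(\delta_{ij}-M_{i,N}).
\end{align*}
Letting $N\to\infty$ gives
\begin{equation}\label{e:M}
[M_i,x^{(j)}]\equiv0,\qquad M_it^{(i)}\equiv0,\qquad g(M_i)\equiv M_i.
\end{equation}
The third identity also shows that $M_i$ is $G^n$-continuous.

Put
\[
T=\tfrac12\sum_i\bigl(M_iF^{(i)}+F^{(i)}M_i\bigr)\equiv\sum_iM_iF^{(i)}.
\]
This operator is odd, selfadjoint, $S_n$-invariant and $G^n$-continuous. By \eqref{e:M},
\begin{align*}
[T,a_l^{(j)}]&\equiv M_j[F,a_l]^{(j)}\equiv0,\\
g(T)-T&\equiv\sum_iM_i(g_i(F)-F)^{(i)}\equiv0,\\
[T,\Phi]&\equiv2\sum_iM_i(F^2)^{(i)}\equiv2.
\end{align*}
The first line gives $[T,a]\in\mathbf J$ for all $a\in A^{\ot n}$. Hence $[T,ab]=[T,a]b+a[T,b]$ is compact, and $T\in\cD(E^{\ot n})$. The other two lines are conditions (1) and (2) of Definition \ref{d:sym}.
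\end{proof}

\section{The power functors and their unbounded representatives}\label{s:fun}

Let $\Pi_n(E,F)\in KK^{G_n}(A^{\ot n},B^{\ot n})$ be the class given by Lemma \ref{l:unique} and Proposition \ref{p:exist}.

\subsection{Functoriality}

\begin{prop}\label{p:functor}
$\Pi_n$ defines a functor $KK^G\to KK^{G_n}$, and $\Pi_n[f]=[f^{\ot n}]$ for equivariant $*$-homomorphisms $f$.
\end{prop}

\begin{proof}
Pulling back along $f:A'\to A$, or pushing forward along $h:B\to B'$, carries symmetric products to symmetric products. So on the level of cycles
\begin{equation}\label{e:nat}
\Pi_n\circ f^*=(f^{\ot n})^*\circ\Pi_n,\qquad \Pi_n\circ h_*=(h^{\ot n})_*\circ\Pi_n.
\end{equation}
The $n$-th tensor powers of the two endpoint evaluations $C([0,1],B)\to B$ are $G_n$-homotopic. Hence $\Pi_n$ is well defined on $KK^G(A,B)$. For the cycle $(B,0)$ of a $*$-homomorphism $f$, the operator $T=0$ is a symmetric product. This gives $\Pi_n[f]=[f^{\ot n}]$.

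Call $x\in KK^G(A,B)$ \emph{good} if
\[
\Pi_n(x\ot_By)=\Pi_n(x)\ot_{B^{\ot n}}\Pi_n(y)\quad\text{for all }y.
\]
Products of good classes are good, and $*$-homomorphisms are good by \eqref{e:nat}.

Suppose that $f:A'\to A$ has an inverse $z\in KK^G(A,A')$. By \eqref{e:nat}, $\Pi_n(z)$ is inverse to $[f^{\ot n}]$. For $y\in KK^G(A',C)$ we have $y=f^*(z\ot_Ay)$, and so
\[
\Pi_n(y)=[f^{\ot n}]\ot_{A^{\ot n}}\Pi_n(z\ot_Ay).
\]
Multiplying by $\Pi_n(z)$ shows that $z$ is good.

By Meyer's equivariant Cuntz picture \cite{Mey00}, every morphism of $KK^G$ is a product of equivariant $*$-homomorphisms and inverses of such. Hence all classes are good.
\end{proof}

\subsection{The unbounded formula}
An \emph{unbounded cycle} $(E,D)$ is given by an odd selfadjoint regular operator $D$ such that
\begin{enumerate}
\item $(1+D^2)^{-1}\in\cJ(E)$;
\item a dense $*$-subalgebra of $A$ preserves the domain of $D$ and has bounded commutators with $D$;
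\item $G$ preserves the domain, and $g(D)-D$ is bounded and norm continuous in $g$.
\end{enumerate}
The bounded transform $b(D)=D(1+D^2)^{-1/2}$ is then a cycle \cite{BJ}. Its equivariance follows from the same integral formula: for bounded selfadjoint $V$, the difference $b(D+V)-b(D)$ lies in $\cJ(E)$ and has norm $O(\|V\|)$.

Also by \cite{BJ}, the closure of $D\ot1+1\ot D'$ is an unbounded cycle which represents the exterior product. In particular $(E^{\ot n},\bD_n)$ is an unbounded $G_n$-cycle, and $\bD_n^2=\sum_i(D^2)^{(i)}$.

\begin{prop}\label{p:unb}
$\Pi_n[E,D]=[E^{\ot n},\bD_n]$.
\end{prop}

\begin{proof}
Put $F=b(D)$ and $T=b(\bD_n)$. The operator $F^{(i)}$ commutes with $\bD_n^2$ and anticommutes with $D^{(j)}$ for $j\ne i$. Therefore
\begin{align*}
[T,F^{(i)}]&=2(D^2)^{(i)}\bigl(1+(D^2)^{(i)}\bigr)^{-1/2}(1+\bD_n^2)^{-1/2}\\
&\ge2(D^2)^{(i)}(1+\bD_n^2)^{-1}.
\end{align*}
Summing over $i$ gives $[T,\Phi]\ge2-2(1+\bD_n^2)^{-1}$. So $T$ is a symmetric product of $(E,F)$. Since $T^2-1\in\cJ(E^{\ot n})$, we have $\chi(T)-T\in\cJ(E^{\ot n})$.
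\end{proof}

This proves Theorem \ref{t:A}\,(1).

\section{Powers of proper algebras}\label{s:prop}

The functor $\Pi_n$ is not additive, so it is not enough to test Theorem \ref{t:A}\,(2) on generators. We must also control powers of mapping cones.

\begin{lemma}\label{l:perm}
The categories $\CI$ are preserved by
\begin{enumerate}
\item restriction to closed subgroups and induction from open subgroups;
\item tensoring with an arbitrary $G$-algebra;
\item the crossed product functor $KK^{G\times F}\to KK^G$ for a finite group $F$.
\end{enumerate}
Moreover, $A\ot A'\in\CI_{G\times G'}$ whenever $A\in\CI_G$ and $A'\in\CI_{G'}$.
\end{lemma}

\begin{proof}
By Theorem \ref{t:MN}\,(1), $\CI$ is generated by the proper algebras. Each functor listed is triangulated, commutes with countable direct sums, and preserves properness; compare \cite[Section 10]{MN}. For the last claim, apply this argument to one variable at a time.
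\end{proof}

Write $\Sigma B=C_0((0,1),B)$. For an equivariant $*$-homomorphism $f:A\to B$ let
\[
\cone(f)=\{(a,b)\in A\oplus C_0((0,1],B):b(1)=f(a)\}.
\]

\begin{lemma}\label{l:cone}
There are $G_n$-invariant ideals $0=I_{-1}\subset I_0\subset\dots\subset I_n=\cone(f)^{\ot n}$ with
\[
I_k/I_{k-1}\cong\Ind_{G_k\times G_{n-k}}^{G_n}\bigl(A^{\ot k}\ot(\Sigma B)^{\ot(n-k)}\bigr).
\]
Each map $I_k\to I_k/I_{k-1}$ has an equivariant completely positive contractive section.
\end{lemma}

\begin{proof}
For $S\subset\{1,\dots,n\}$ let $A_S$ be the tensor product with $A$ in the positions of $S$ and $B$ elsewhere. For $S'\subset S$ let $f_{S,S'}:A_S\to A_{S'}$ be induced by $f$.

The extension $\Sigma B\to\cone(f)\to A$ is semisplit, so $\cone(f)\ot Z=\cone(f\ot\id_Z)$ for every $Z$. By iteration, $\cone(f)^{\ot n}$ is the algebra of families
\[
\xi_S\in C_0\bigl((0,1]^{S^c},A_S\bigr)
\]
such that, for $S'\subset S$, the restriction of $\xi_{S'}$ to the face $\{t_i=1:i\in S\setminus S'\}$ is $f_{S,S'}\circ\xi_S$.

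Let $I_k$ consist of the families with $\xi_S=0$ for $|S|>k$. The map $\xi\mapsto(\xi_S)_{|S|=k}$ sends $I_k$ to
\[
Q_k=\bigoplus_{|S|=k}C_0\bigl((0,1)^{S^c},A_S\bigr),
\]
with kernel $I_{k-1}$. The algebra $Q_k$ is the induced algebra in the statement, so it remains to construct a section.

Let $\zeta\in Q_k$ and $t\in(0,1]^{(S')^c}$, and put $t_i=1$ for $i\in S'$. There is at most one set $S$ with $|S|=k$ and
\[
\tau:=\min_{i\in S}t_i>t_j\quad\text{for all }j\notin S,
\]
where $\tau=1$ if $k=0$. If such an $S$ exists, it contains $S'$, and we put
\[
\xi_{S'}(t)=\tau\,f_{S,S'}\Bigl(\zeta_S\bigl((t_j/\tau)_{j\notin S}\bigr)\Bigr).
\]
Otherwise we put $\xi_{S'}(t)=0$.

This expression tends to $0$ if $\tau\to0$, or if some $t_j/\tau$ tends to $0$ or $1$. So $\xi_{S'}$ is continuous and vanishes at infinity. The face conditions hold by construction. Moreover $\xi_{S'}=0$ for $|S'|>k$, and $\xi_{S'}=\zeta_{S'}$ for $|S'|=k$. Thus $\zeta\mapsto\xi$ is an equivariant section. At each point it is a $*$-homomorphism multiplied by a number in $[0,1]$, so it is completely positive and contractive.
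\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}\,(2)]
Let $\mathcal S$ be the class of $G$-algebras $A$ with $A^{\ot n}\in\CI_{G_n}$ for all $n\ge1$. We check that $\mathcal S$ is localizing and contains the proper algebras.

If $A$ is proper over $X$, then $A^{\ot n}$ is proper over the $G_n$-space $X^n$. So $A\in\mathcal S$.

By Proposition \ref{p:functor}, $\mathcal S$ is closed under $KK^G$-equivalence. It is closed under suspension, because $(\Sigma A)^{\ot n}=C_0(\mathbb R^n)\ot A^{\ot n}$. By Bott periodicity it is closed under desuspension.

The algebra $(\bigoplus_jA_j)^{\ot n}$ is a countable direct sum of algebras
\[
\Ind_{\prod_jG_{n_j}}^{G_n}\Bigl(\bigotimes_jA_j^{\ot n_j}\Bigr),\qquad\sum_jn_j=n.
\]
By Lemma \ref{l:perm}, $\mathcal S$ is therefore closed under countable direct sums.

Finally let $f:A\to B$ be an equivariant $*$-homomorphism with $A,B\in\mathcal S$. All subquotients in Lemma \ref{l:cone} lie in $\CI_{G_n}$, and the extensions there give exact triangles. Hence $\cone(f)\in\mathcal S$. Every exact triangle is isomorphic to a mapping cone triangle, so $\mathcal S$ is localizing.
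\end{proof}

\section{The $\lambda$-ring of Fredholm representations}\label{s:lam}

For $A=B=\C$ the unbounded formula turns the axioms of a $\lambda$-ring into isomorphisms of cycles. We first check that it is always available.

\begin{lemma}\label{l:lift}
Let $(H,F)$ be a cycle for $R(G)$ on which $\C$ acts unitally. Its class is represented by an unbounded cycle on the same representation $H$.
\end{lemma}

\begin{proof}
After a compact perturbation, $F$ is a partial isometry. Let $p=1-F^2$ be its finite rank kernel projection. Here $J=\cK(H)$. For an even strictly positive compact operator $s_0$, the operator
\[
s=p+(1-p)s_0(1-p)+Fs_0F
\]
is even, compact, strictly positive and commutes with $F$. Normalize it, apply Lemma \ref{l:weight}, and put $D=Fw(s)$.

The operator $D$ has compact resolvent, and $b(D)-F$ is compact. The operators
\[
g(FW_N)-FW_N=g(F)\bigl(g(W_N)-W_N\bigr)+\bigl(g(F)-F\bigr)W_N
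\]
converge in norm, locally uniformly in $g$. Also $FW_N\to D$ in the strong resolvent sense. So $g(D)$ is a bounded perturbation of $D$ which depends continuously on $g$.
\end{proof}

\subsection{Schur operations}
Restrict $\Pi_n$ to the diagonal subgroup $G\times S_n\subset G_n$. Averaging over $S_n$ and decomposing into isotypic parts gives
\[
R(G\times S_n)=R(G)\ot R(S_n).
\]
Let $V_\nu$ be the irreducible representation attached to a partition $\nu$ of $n$. Define $s_\nu(x)\in R(G)$ by
\[
\Pi_n(x)=\sum_\nu s_\nu(x)\ot[V_\nu].
\]
If $x=[H,D]$, then $s_\nu(x)$ is represented by $\bD_n$ on $\Hom_{S_n}(V_\nu,H^{\ot n})$.

The Schur functions $s_\nu$ form a basis of the ring $\Lambda$ of symmetric functions. So we obtain $f(x)$ for every $f\in\Lambda$ by linearity, with $1(x)=1$. Put $\lambda^n(x)=e_n(x)$, where $e_n$ is the $n$-th elementary symmetric function.

\begin{proof}[Proof of Theorem \ref{t:A}\,(3)]
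We use the dictionary between $\Lambda$ and the representations of the symmetric groups \cite[Chapter I]{Mac}. Let $x=[H,D]$ and $y=[H',D']$.

\emph{Products in $\Lambda$.} We have $\bD_{k+l}=\bD_k\ot1+1\ot\bD_l$. Hence the restriction of $\Pi_{k+l}(x)$ to $S_k\times S_l$ is the exterior product of $\Pi_k(x)$ and $\Pi_l(x)$. By Frobenius reciprocity, $f\mapsto f(x)$ is a ring homomorphism.

\emph{Sums.} The decomposition
\[
(H\oplus H')^{\ot n}=\bigoplus_k\Ind_{S_k\times S_{n-k}}^{S_n}\bigl(H^{\ot k}\ot H'^{\ot(n-k)}\bigr)
\]
respects the operators. Taking sign components gives
\[
\lambda^n(x+y)=\sum_k\lambda^k(x)\lambda^{n-k}(y).
\]

\emph{Products in $R(G)$.} By functoriality $\Pi_n(xy)=\Pi_n(x)\Pi_n(y)$. Taking sign components gives
\[
\lambda^n(xy)=\sum_\nu s_\nu(x)s_{\nu'}(y),
\]
where $\nu'$ is the conjugate partition. By the dual Cauchy identity, this is the universal polynomial for $\lambda^n$ of a product.

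\emph{Composition.} The $m$-th power of the cycle for $s_\nu(x)$ is given by $\bD_{nm}$ on $\Hom_{S_n^m}(V_\nu^{\ot m},H^{\ot nm})$. Consequently $s_\kappa(s_\nu(x))$ is represented by $\bD_{nm}$ on
\[
\Hom_{S_{nm}}\Bigl(\Ind_{S_n\wr S_m}^{S_{nm}}(V_\nu^{\ot m}\ot V_\kappa),\,H^{\ot nm}\Bigr).
\]
The induced representation corresponds to the plethysm $s_\kappa\circ s_\nu$. Thus $\lambda^m(\lambda^n(x))=(e_m\circ e_n)(x)$, which is the universal polynomial for a composition.

Clearly $\lambda^1=\id$, and $\lambda^n(1)=0$ for $n\ge2$. These are the axioms of a special $\lambda$-ring \cite{AT}. The construction commutes with pulling back along continuous homomorphisms of groups.
\end{proof}

On finite dimensional representations, $\lambda^n$ is the usual exterior power. So for compact groups we recover the classical structure. In particular, the index $\ind:R(G)\to\Z$ satisfies
\[
\ind\lambda^n(x)=\binom{\ind x}{n}.
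\]
The Adams operations $\psi^k$, given by the power sums in $\Lambda$, are ring endomorphisms of $R(G)$.

\subsection{Two $\lambda$-ideals}
Let $\fp(G)\subset R(G)$ consist of the classes that factor through an object of $\CI_G$. Let $\ft(G)$ consist of the classes with a \emph{tempered} representative, that is, one weakly contained in the regular representation. Both sets are ideals, the second by Fell's absorption principle.

The group $G$ has the strong Baum--Connes property if and only if $1\in\fp(G)$. By definition it is $K$-amenable if and only if $1\in\ft(G)$ \cite{Cu,JV}.

\begin{prop}\label{p:ideal}
$\fp(G)$ and $\ft(G)$ are stable under $\lambda^n$ and $\psi^n$ for $n\ge1$.
\end{prop}

\begin{proof}
It suffices to treat $\lambda^n$, since $\psi^n$ is a polynomial in the $\lambda^k$ without constant term. For $\ft(G)$, note that subrepresentations of tensor powers of a tempered representation are tempered.

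Let $x$ factor through $A\in\CI_G$. By Theorem \ref{t:A}\,(1),(2) and Lemma \ref{l:perm}, $\Pi_n(x)$ factors in $KK^{G\times S_n}$ through $A^{\ot n}\in\CI_{G\times S_n}$. Its descent
\[
j\in KK^G\bigl(C^*(S_n),C^*(S_n)\bigr)
\]
therefore factors through $A^{\ot n}\rtimes S_n\in\CI_G$. The class $\lambda^n(x)$ is obtained from $j$ by precomposing with the sign projection $\C\to C^*(S_n)$ and postcomposing with the trivial representation. So $\lambda^n(x)\in\fp(G)$.
\end{proof}

\begin{cor}
Let $\mathfrak i$ be $\fp(G)$ or $\ft(G)$. Each of the groups $\ind(\mathfrak i)$ and $\mathfrak i\cap\Z$ is either $0$ or $\Z$. In particular, if the unit of $R(G)\ot\mathbb Q$ lies in $\mathfrak i\ot\mathbb Q$, then $1\in\mathfrak i$.
\end{cor}

\begin{proof}
If $\ind x=m>0$, then $\ind\lambda^m(x)=1$. Also $\lambda^m(m)=1$.
\end{proof}

\section{Application: finite index subgroups and extensions}\label{s:ext}

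Let $H\subset G$ be open of finite index $n$. Choose coset representatives $r_1,\dots,r_n$ and write $gr_i=r_{\sigma_g(i)}h_i(g)$ with $h_i(g)\in H$. The maps $h_i$ and $\sigma$ give the classical embedding $G\to H\wr S_n$. Its image is closed, since this holds on the open normal core of $H$.

\begin{proof}[Proof of Theorem \ref{t:B}]
(1) If $\C\in\CI_H$, then $\C=\C^{\ot n}\in\CI_{H\wr S_n}$ by Theorem \ref{t:A}\,(2). Restricting to $G$ gives $\C\in\CI_G$.

Suppose next that $1\in R(H)$ is represented on a tempered representation $E$. Then $1=\Pi_n(1)$ is represented on $E^{\ot n}$, which is tempered for $H^n$. As a representation of $H\wr S_n$, it is contained in the representation induced from its restriction to the finite index subgroup $H^n$. So it is tempered for $H\wr S_n$, and hence for $G$.

(2) Every compact subgroup of $Q$ lies in a compact open one. So $\CI_Q$ is generated by the algebras $\Ind_U^QB$ with $U$ compact open. The functor $\varphi^*:KK^Q\to KK^G$ is triangulated and commutes with direct sums. Since $\C\in\CI_Q$, it suffices to show that $\varphi^*\Ind_U^QB\in\CI_G$.

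Decompose $Q/U$ into $G$-orbits. This writes $\varphi^*\Ind_U^QB$ as a countable direct sum of algebras $\Ind_L^GB'$, where $L=\varphi^{-1}(qUq^{-1})$ for some $q\in Q$.

Any two compact open subgroups of $Q$ are commensurable. So $L$ shares an open subgroup of finite index with the preimage in the hypothesis. By restriction and part (1), $\C\in\CI_L$. Lemma \ref{l:perm} now gives $B'\in\CI_L$ and $\Ind_L^GB'\in\CI_G$.

For an extension of countable groups, take the trivial subgroup of $Q$.

(3) By \cite[Theorem 2.1]{Cu}, a countable group $L$ is $K$-amenable if and only if $C^*(L)\to C^*_r(L)$ is a $KK$-equivalence. In that case $B\rtimes L\to B\rtimes_rL$ is a $KK$-equivalence for all $B$.

The $G$-algebras $A$ for which $A\rtimes G\to A\rtimes_rG$ is a $KK$-equivalence form a localizing subcategory of $KK^G$. Let $L$ be the preimage of a finite subgroup of $G/N$. It is $K$-amenable by (1). By Green's imprimitivity theorem, the subcategory therefore contains every $\Ind_L^GB$. As in (2), it then contains $\C$.

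Amenable groups have the strong Baum--Connes property by \cite{HK}.
\end{proof}

\begin{cor}
Let $N$ be a normal subgroup of a countable group $G$. Suppose that $N$ has the strong Baum--Connes property and that $G/N$ satisfies the Baum--Connes conjecture with coefficients. Then $G$ satisfies the conjecture with coefficients.
\end{cor}

\begin{proof}
By \cite{OO} or \cite[Theorem 3.3]{CE}, it suffices that the preimage of each finite subgroup of $G/N$ satisfies the conjecture with coefficients. This follows from Theorem \ref{t:B}\,(1).
\end{proof}

\section{Application: Dirac--Schr\"odinger operators and the assembly map}\label{s:DS}

\subsection{From non-zero index to index one}
By Theorem \ref{t:MN}\,(2), every $y\in\fp(G)$ has the form $\eta'\ot_\sP\delta$ with $\eta'\in KK^G(\C,\sP)$. For such a factorization,
\begin{equation}\label{e:act}
y\cdot\id_\sP=\delta\ot_\C\eta'.
\end{equation}
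Indeed, both sides have the same composite with $\delta$, and composition with $\delta$ is injective on $KK^G(\sP,\sP)$.

\begin{prop}\label{p:rational}
Let $G$ be locally compact. Suppose that some $x\in\fp(G)$ restricts to the same integer $m\ne0$ on all compact subgroups. Then $G$ has a dual Dirac morphism. This applies in particular if $\delta\ot_\C\eta=m\cdot\id_\sP$ for some $\eta$.
\end{prop}

\begin{proof}
We may assume that $m>0$. The class $y=\lambda^m(x)$ lies in $\fp(G)$ and restricts to $1$ on every compact subgroup. Write $y=\eta'\ot_\sP\delta$.

By \eqref{e:act}, $e=\delta\ot_\C\eta'$ is a weak equivalence $\sP\to\sP$. It is therefore invertible by Theorem \ref{t:MN}\,(2). The class $\eta'\ot_\sP e^{-1}$ is a dual Dirac morphism.

For the last claim, take $x=\eta\ot_\sP\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
We have $x\in\fp(G)$, and we may assume that $m=\ind x>0$. Let $F$ be a finite subgroup whose order divides $k$. The character of $\psi^k(x)|_F$ at $g$ is the character of $x|_F$ at $g^k=1$. So $\psi^k(x)|_F=m$.

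If the finite subgroups have bounded order, one $k$ serves for all of them. Proposition \ref{p:rational} then gives a $\gamma$-element.

In general put
\[
y_k=\lambda^m\bigl(\psi^k(x)\bigr)\in\fp(G),
\]
so that $y_k|_F=1$ whenever $|F|$ divides $k$. Let $S\subset1+\fp(G)$ be the multiplicative set generated by the elements $1-y_k$.

Fix $A$ and consider
\[
h(Z)=K_*\bigl((Z\ot A)\rtimes_rG\bigr).
\]
This is a homological functor from $KK^G$ to $R(G)$-modules, and it commutes with countable direct sums. Localization is exact, so the objects $Z$ with $S^{-1}h(Z)=0$ form a localizing subcategory. The ring $R(G)$ acts on $\Ind_F^GB$ through restriction to $F$. Hence this subcategory contains all algebras induced from finite subgroups, and therefore it contains $\sP$.

Let $\alpha\in h(\sP)$ lie in the kernel of $\mu_A=h(\delta)$. By \eqref{e:act}, every element of $\fp(G)$ annihilates $\alpha$. So $u\alpha=\alpha$ for all $u\in S$. Since $S^{-1}h(\sP)=0$, some $u\in S$ annihilates $\alpha$. Thus $\alpha=0$.
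\end{proof}

\subsection{Spectral flow}
We now work in the setting of \cite[Section 8]{KL}. Let $M$ be a complete oriented Riemannian manifold. Let $D_2$ be a symmetric first order elliptic operator of bounded propagation speed on a hermitian bundle over $M$. Let $\{D_1(x)\}_{x\in M}$ be selfadjoint operators on a separable Hilbert space $H$, subject to the following conditions.
\begin{enumerate}
\item[(A1)] They have a common domain $W$, compactly embedded in $H$, and their graph norms are uniformly equivalent.
\item[(A2)] The map $D_1:M\to\cL(W,H)$ is weakly differentiable with uniformly bounded derivative.
\item[(A3)] For some $c>0$, the spectrum of $D_1(x)$ misses $(-c,c)$ for all $x$ outside a compact set.
\end{enumerate}
By \cite[Theorem 1.2]{KL}, the operator $\kappa D_1+iD_2$ is Fredholm for large $\kappa>0$. Its index is the spectral flow
\[
\operatorname{SF}(D_1,D_2)=[D_1]\ot_{C_0(M)}[D_2]\in\Z.
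\]
Here $[D_1]\in K_1(C_0(M))$ is the class of $b(\rho^{-1}D_1)$, for a suitable strictly positive $\rho\in C_0(M)$.

Choose a continuous odd function $\chi$ equal to the sign function outside $(-c,c)$, and put $F_1(x)=\chi(D_1(x))$. By (A3), $F_1-b(\rho^{-1}D_1)\in C_0(M,\cK(H))$. So $F_1$ also represents $[D_1]$.

Finally, let a countable group $G$ act properly and isometrically on $M$. Assume that the action lifts to the bundle and commutes with $D_2$. We call the family $D_1$ \emph{almost equivariant} if
\begin{enumerate}
\item[(A4)] $C_0(M,H)$ has the structure of a $G$-equivariant Hilbert $C_0(M)$-module for which $g(F_1)-F_1\in C_0(M,\cK(H))$ for all $g\in G$.
\end{enumerate}

\begin{theorem}\label{t:DS}
Assume \textup{(A1)--(A4)}, and suppose that $\kappa D_1+iD_2$ has non-zero index for large $\kappa$. Then the Baum--Connes assembly map of $G$ is injective for all separable coefficient algebras. If the finite subgroups of $G$ have bounded order, then $G$ has a $\gamma$-element.
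\end{theorem}

\begin{proof}
By (A4), $F_1$ defines a class in $KK_1^G(\C,C_0(M))$. The invariant operator $D_2$ defines a class in $KK^G_1(C_0(M),\C)$. Their product $x\in R(G)$ factors through the proper algebra $\Sigma C_0(M)$. Forgetting the group action gives
\[
\ind x=\operatorname{SF}(D_1,D_2)\ne0.
\]
Theorem \ref{t:C} now applies.
\end{proof}

\begin{thebibliography}{CEKN22}
\bibitem[Ati66]{At} M.~F. Atiyah, \emph{Power operations in $K$-theory}, Quart. J. Math. Oxford (2) \textbf{17} (1966), 165--193.
\bibitem[AtTa69]{AT} M.~F. Atiyah and D.~O. Tall, \emph{Group representations, $\lambda$-rings and the $J$-homomorphism}, Topology \textbf{8} (1969), 253--297.
\bibitem[BaJu83]{BJ} S. Baaj and P. Julg, \emph{Th\'eorie bivariante de Kasparov et op\'erateurs non born\'es dans les $C^*$-modules hilbertiens}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{296} (1983), 875--878.
\bibitem[Bun23]{Bu} U. Bunke, \emph{$K$-theory of crossed products via homotopy theory}, arXiv:2311.06562.
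\bibitem[ChEc01]{CE} J. Chabert and S. Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. \textbf{6} (2001), 127--183.
\bibitem[CEKN22]{CEKN} S. Chakraborty, S. Echterhoff, J. Kranz and S. Nishikawa, \emph{$K$-theory of non-commutative Bernoulli shifts}, arXiv:2210.09209.
\bibitem[CGM93]{CGM} A. Connes, M. Gromov and H. Moscovici, \emph{Group cohomology with Lipschitz control and higher signatures}, Geom. Funct. Anal. \textbf{3} (1993), 1--78.
\bibitem[CoSk84]{CS} A. Connes and G. Skandalis, \emph{The longitudinal index theorem for foliations}, Publ. Res. Inst. Math. Sci. \textbf{20} (1984), 1139--1183.
\bibitem[Cun83]{Cu} J. Cuntz, \emph{$K$-theoretic amenability for discrete groups}, J. Reine Angew. Math. \textbf{344} (1983), 180--195.
\bibitem[HiKa01]{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.
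\bibitem[HHR16]{HHR} M.~A. Hill, M.~J. Hopkins and D.~C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. (2) \textbf{184} (2016), 1--262.
\bibitem[Izu19]{Iz} M. Izumi, \emph{The $K$-theory of the flip automorphisms}, Adv. Stud. Pure Math. \textbf{80} (2019), 123--137.
\bibitem[JuVa84]{JV} P. Julg and A. Valette, \emph{$K$-theoretic amenability for $SL_2(\mathbb Q_p)$, and the action on the associated tree}, J. Funct. Anal. \textbf{58} (1984), 194--215.
\bibitem[KaLe13]{KL} J. Kaad and M. Lesch, \emph{Spectral flow and the unbounded Kasparov product}, Adv. Math. \textbf{248} (2013), 495--530.
\bibitem[Kas88]{Kas} G.~G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988), 147--201.
\bibitem[Kuc97]{Kuc} D. Kucerovsky, \emph{The $KK$-product of unbounded modules}, $K$-Theory \textbf{11} (1997), 17--34.
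\bibitem[Mac95]{Mac} I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second ed., Oxford University Press, 1995.
\bibitem[Mes14]{Mes} B. Mesland, \emph{Unbounded bivariant $K$-theory and correspondences in noncommutative geometry}, J. Reine Angew. Math. \textbf{691} (2014), 101--172.
\bibitem[Mey00]{Mey00} R. Meyer, \emph{Equivariant Kasparov theory and generalized homomorphisms}, $K$-Theory \textbf{21} (2000), 201--228.
\bibitem[Mey25]{Mey25} R. Meyer, \emph{The Baum--Connes conjecture for extensions}, arXiv:2508.05726.
\bibitem[MeNe06]{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.
\bibitem[Oyo01]{OO} H. Oyono-Oyono, \emph{Baum--Connes conjecture and extensions}, J. Reine Angew. Math. \textbf{532} (2001), 133--149.
\bibitem[Sch07]{Sch} T. Schick, \emph{Finite group extensions and the Baum--Connes conjecture}, Geom. Topol. \textbf{11} (2007), 1767--1775.
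\end{thebibliography}
\end{document}
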